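# Combustion fronts in stationary ergodic media: homogenization in the plane and its failure in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reaction–diffusion equations with ignition reactions homogenize in every stationary ergodic medium in dimension two. No mixing, isotropy or convexity is assumed. We also prove that this is false in every dimension $d\ge3$, already for $u_t=\Delta u+a(x,\omega)g(u)$ with any given ignition profile $g$. The planar result comes from a general theorem: every stationary ergodic, monotone, finite-range growth rule on $\mathbb Z^2$ has a deterministic Hamilton–Jacobi limit.

## 1. Introduction

Freidlin and Spiliopoulos [FS, Theorem 3.4] studied the heat equation with a nonlinear boundary flux in a narrow domain with cross-sections $\epsilon D_x$, $x\in\mathbb R^d$. As $\epsilon\to0$, and after a change of time unit, it reduces to
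$$u_t=\mathcal Lu+f(x,u),\qquad \mathcal Lu=V^{-1}\operatorname{div}(V\nabla u).\tag{1}$$
Here $V(x)=|D_x|$, and $f$ is the boundary reaction multiplied by $|\partial D_x|/|D_x|$. They deduced that KPP fronts in stationary ergodic tubes ($d=1$) have a deterministic speed.

The underlying question goes back to Gärtner and Freidlin [GF]: *does ergodicity of the medium alone force fronts to obey a deterministic law on large scales?*

### Previous results

For KPP reactions the answer is yes in every dimension, because the linearization at $u=0$ governs the front; see Lions–Souganidis [LS] and Zlatoš [Z2]. For ignition reactions no such linearization is available. The best results, all for $V\equiv1$, are the following.

- For $d=1$ the answer is yes (Nolen–Ryzhik [NR]).
- For $d\le3$, fronts have bounded width (Zlatoš [Z1]), and localized data develop a deterministic Wulff shape (Lin–Zlatoš [LZ]). Homogenization follows if this shape has no corners, for example in isotropic media [LZ]. However, corners occur even in planar periodic media [CLM, LZ].
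- For $d\le 3$, homogenization holds if the medium has finite range of dependence, or is quantitatively approximable by such media (Zhang–Zlatoš [ZZ1, ZZ2]). The proof uses concentration estimates, following Armstrong–Cardaliaguet [AC].

To my knowledge, the general stationary ergodic case was open in every dimension $d\ge2$, including the existence of a speed for flat fronts. We settle it.

### Results

We assume that there are constants $M\ge1$ and $\theta\in(0,1/3]$, and a continuous strictly increasing function $\gamma$ with $\gamma(0)=0$, such that the following holds.

**(I)** $V\ge 1/M$ and $\|V\|_{C^{1,1}}\le M$. The function $f$ is $M$-Lipschitz, vanishes for $u\ge1$, and is nonincreasing in $u$ on $[1-\theta,1]$. For each $x$ there is an ignition temperature $\vartheta(x)\in[\theta,1-2\theta]$ with
$$f(x,u)=0\quad(u\le\vartheta(x)),\qquad f(x,u)\ge\gamma\big(\min\{u-\vartheta(x),1-u\}\big)\quad(\vartheta(x)\le u\le1).$$

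This class contains the pure ignition reactions of [ZZ1]. All solutions take values in $[0,1]$.

**Theorem 1.** Let $d=2$, and let $(V,f)$ be stationary ergodic and satisfy (I). There is a deterministic, Lipschitz, positively 1-homogeneous function $H$, positive away from $0$, such that almost surely the following holds.

Let $\varphi$ be Lipschitz, and let $U$ be the viscosity solution of
$$U_t+H(\nabla U)=0,\qquad U(0,\cdot)=\varphi.\tag{2}$$
Let $u^\varepsilon$ solve (1). Suppose that for every $\beta>0$ and all small $\varepsilon$,
$$u^\varepsilon(0,x)\ge1-\theta\ \text{ where }\varphi(\varepsilon x)\le-\beta,\qquad u^\varepsilon(0,x)\le\beta\ \text{ where }\varphi(\varepsilon x)\ge\beta .$$
Then $u^\varepsilon(t/\varepsilon,x/\varepsilon)$ converges locally uniformly to $1$ on $\{t>0,\ U<0\}$ and to $0$ on $\{t>0,\ U>0\}$.

For example, one may take $u^\varepsilon(0,x)=\mathbf 1_O(\varepsilon x)$ for an open set $O$, with $\varphi$ its signed distance function. In particular, a flat front with unit normal $e$ has speed $H(e)$. Combined with [FS, Theorem 3.4], Theorem 1 gives the law of motion of ignition fronts in thin random layers. As in [FS], the thickness is sent to zero first.

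**Theorem 2.** Let $d\ge3$, $K>1$ and $\vartheta\in(0,1)$. Let $g$ be Lipschitz, zero on $[0,\vartheta]\cup\{1\}$, and positive on $(\vartheta,1)$. There are constants $c_+\ge Kc_->0$ and a stationary ergodic, uniformly Lipschitz field $a$, bounded between two positive constants, with the following property. Let
$$u_t=\Delta u+a(x,\omega)g(u),\qquad u(0,\cdot)=\mathbf 1_{\{x_3<0\}}.$$
Almost surely there are times $t_m,t_m'\to\infty$ and points $y_m,y_m'$ such that
$$y_m/t_m\to c_-e_3,\qquad y_m'/t_m'\to c_+e_3,\qquad u(t_m,y_m)<\vartheta<u(t_m',y_m').$$

A front speed would have to be both at most $c_-$ and at least $c_+$. So none exists, and homogenization fails.

Theorem 1 rests on a result about growth models. Let $B_r(x)$ denote the closed ball, and let $(\tau_z)_{z\in\mathbb Z^2}$ be an ergodic measure-preserving action. A *growth rule* is a measurable family of maps $\Phi=\Phi_\omega$ on subsets of $\mathbb Z^2$ such that, for some constant $R\ge1$:

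- $\Phi$ is monotone and $\Phi(\emptyset)=\emptyset$;
- whether $x\in\Phi(A)$ depends on $A$ only through $A\cap B_R(x)$ (*locality*);
- $\Phi(A)$ contains $A$ and all its nearest neighbours;
- $\Phi_\omega(z+A)=z+\Phi_{\tau_z\omega}(A)$.

Define $G\varphi(x)=\min\{s:x\in\Phi(\{\varphi\le s\})\}$, so that $\{G^n\varphi\le s\}=\Phi^n(\{\varphi\le s\})$. Lattice functions are evaluated at real points by rounding down. When we apply $\Phi$ to a subset of $\mathbb R^2$, we mean its lattice points.

**Theorem 3.** For every growth rule on $\mathbb Z^2$ there is a deterministic, $R$-Lipschitz, positively 1-homogeneous $H$, positive away from $0$, with the following property. Almost surely, for every Lipschitz $\varphi$, the function $G^{\lfloor t/\varepsilon\rfloor}[\varphi(\varepsilon\,\cdot)](x/\varepsilon)$ converges locally uniformly to the solution of (2).

**Corollary 4.** Let $F(x,p,\omega)$, with $x,p\in\mathbb R^2$, be stationary ergodic and positively 1-homogeneous in $p$. Assume
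$$|p|/M\le F\le M|p|,\qquad |F(x,p)-F(y,q)|\le M(|p-q|+|p||x-y|).$$
Then $U^\varepsilon_t+F(x/\varepsilon,\nabla U^\varepsilon,\omega)=0$ with Lipschitz initial data homogenizes almost surely to an equation of the form (2).

For nonconvex $F$ this was known under finite range of dependence [AC]. Without homogeneity in $p$, planar homogenization can fail [Zi, FeS].

### The idea of the proofs

Subadditivity for a point source gives front speeds only in directions normal to the Wulff shape at its smooth points. Our main observation is that in the plane subadditivity can be used again.

Suppose two directions have speeds. They determine a convex wedge and a concave wedge. After a stationary correction of their sides, the first yields a subadditive process and the second a superadditive one. Either one of the limit shapes has a smooth point with a new normal, or the two vertices move at the same velocity and trap every intermediate flat front. So the set of directions that have a speed has no gaps.

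In three dimensions, wires of highly reactive material can pass each other. We use them to build a logical circuit that plays a two-player game with no asymptotic value.

## 2. Planar growth rules

### 2.1. Preliminaries

The operator $G$ is monotone. It commutes with adding constants and with multiplying by positive constants. It also satisfies
$$|G^n\varphi(x)-G^n\tilde\varphi(x)|\le\max_{B_{Rn}(x)}|\varphi-\tilde\varphi|,\qquad \min_{B_R(x)}\varphi\le G\varphi(x)\le\min_{B_1(x)}\varphi.\tag{3}$$
If $\varphi$ is $\kappa$-Lipschitz, then $0\le G^n\varphi-G^{n+1}\varphi\le R\kappa$. Moreover $G^{n+1}\varphi(x)\le G^n\varphi(y)$ for neighbours $x,y$. Hence $G^n\varphi(x)$ is Lipschitz in $(n,x)$.

For $A\neq\emptyset$ let $T_A(x)=\min\{n:x\in\Phi^n(A)\}$. The values of $T_A$ at neighbouring sites differ by at most $1$, and
$$T_A\ge\operatorname{dist}(\cdot,A)/R,\qquad G^nT_A=(T_A-n)_+ .$$

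**Lemma 5.** Suppose $Y_n\to0$ almost surely. For almost every $\omega$ there is a set $\mathcal Z\subset\mathbb Z^2$ such that $\operatorname{dist}(x,\mathcal Z)=o(|x|)$ as $|x|\to\infty$ and $\sup_{z\in \mathcal Z}|Y_n(\tau_z\omega)|\to0$.

*Proof.* By Egorov's theorem, the convergence is uniform on an event $E$ of positive probability. Take $\mathcal Z=\{z:\tau_z\omega\in E\}$. By the ergodic theorem, for every square $Q$ with rational vertices, $\mathcal Z$ meets $NQ$ for all large $N$. ∎

Put $\ell_p(x)=p\cdot x$ and
$$H^+(p)=\limsup_n\frac{-G^n\ell_p(0)}n,\qquad H^-(p)=\liminf_n\frac{-G^n\ell_p(0)}n .$$
These functions are positively 1-homogeneous, $R$-Lipschitz, and at least $|p|_\infty$. By the Lipschitz bound in $x$ they are shift invariant, hence deterministic. Lemma 5 and the Lipschitz bounds show that almost surely, for all $p$ and $J$,
$$H^-(p)-o(1)\le\frac{p\cdot x-G^n\ell_p(x)}n\le H^+(p)+o(1)\quad\text{uniformly for }|x|\le Jn.\tag{4}$$
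In particular,
$$H^\pm(p)=1\quad\Longrightarrow\quad T_{\{\ell_p\le0\}}(x)=(p\cdot x)_++o(|x|).\tag{5}$$

Our goal is to show that the closed cone $\mathcal K=\{H^+=H^-\}$ is all of $\mathbb R^2$. The next lemma adapts the argument of [LZ] for smooth points of the Wulff shape.

**Lemma 6.** Let $A$ and $S$ be deterministic. Suppose that almost surely $T_A(Nx)/N\to S(x)$ uniformly in a neighbourhood of $x_0$. If $S(x_0)>0$ and $S$ is differentiable at $x_0$ with gradient $q$, then $H^\pm(q)=1$.

*Proof.* Fix a large integer $k$ and put $N=kn$. By Lemma 5 there are points $z_n=-Nx_0+o(n)$ such that the assumed convergence is uniform over the environments $\tau_{z_n}\omega$. Therefore, for $|y|\le Rn$,
$$|T_{z_n+A}(y)-NS(x_0)-q\cdot y|\le\delta_kn+o(n),$$
where $\delta_k\to0$ as $k\to\infty$. For large $k$ and $n$ we have $T_{z_n+A}(0)>n$, so $G^nT_{z_n+A}(0)=T_{z_n+A}(0)-n$. Now (3) gives $|G^n\ell_q(0)+n|\le2\delta_kn+o(n)$. Let $n\to\infty$ and then $k\to\infty$. ∎

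### 2.2. Stationary barriers

An infinite straight front may be delayed somewhere along its length. We therefore need corrected fronts that advance at a guaranteed rate everywhere.

**Lemma 7.**

(a) If $H^-(p)>1$, there is a stationary field $v\ge0$ such that $w=\ell_p+v$ satisfies $Gw\le w-1$.

(b) If $H^+(p)<1$, there is a stationary field $v\le0$ such that $w=\ell_p+v$ satisfies $Gw\ge w-1$.

In both cases $v(x)=o(|x|)$ almost surely.

*Proof.* (a) Set $w_0=\ell_p$ and $w_{k+1}=\max\{\ell_p,1+Gw_k\}$. The fields $v_k=w_k-\ell_p$ are stationary, bounded, nonnegative, and nondecreasing in $k$. By (3), $|w_{k+1}-w_k|\le1+R|p|$, and $w_{k+1}(x)\le w_k(y)+1+|p|$ for neighbours $x,y$. Hence the $v_k$ have a common Lipschitz constant $\kappa\ge1$. Since $w_k\le w_{k+1}$, we have $w_k\le1+Gw_k$ wherever $v_k>0$.

Suppose that $v_k(0)\to\infty$ at some $\omega$ satisfying (4). Choose $\delta>0$ with $1+R\delta<H^-(p)$. Let $x_k$ maximize $v_k(x)-\delta|x|$, and put
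$$m_k=v_k(x_k),\qquad n=n_k=\lfloor m_k/(2\kappa R)\rfloor .$$
Then $m_k\ge v_k(0)+\delta|x_k|$, so $n_k\to\infty$ and $|x_k|=O(n_k)$. On $B_{Rn}(x_k)$ we have $0<v_k\le m_k+\delta Rn$. Consequently
$$p\cdot x_k+m_k=w_k(x_k)\le n+G^nw_k(x_k)\le n+G^n\ell_p(x_k)+m_k+\delta Rn .$$
This contradicts the left inequality in (4).

So $v_k$ increases to a finite, stationary, Lipschitz field $v$, and $w\ge1+Gw$. Lemma 5 with $Y_n=v(0)/n$, together with the Lipschitz bound, gives $v(x)=o(|x|)$.

(b) Use $w_{k+1}=\min\{\ell_p,1+Gw_k\}$. The same Lipschitz bounds hold, and $w_k\ge1+Gw_k$ wherever $v_k<0$. If $v_k(0)\to-\infty$, maximize $|v_k(x)|-\delta|x|$, where $1-R\delta>H^+(p)$. The reversed computation gives $p\cdot x_k-G^n\ell_p(x_k)\ge(1-R\delta)n$. This contradicts the right inequality in (4). Conclude as in (a). ∎

### 2.3. The wedge argument

**Proposition 8.** If $p_1,p_2\in\mathcal K$ are linearly independent, then $\mathcal K$ contains a point $a_1p_1+a_2p_2$ with $a_1,a_2>0$.

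*Proof.* Normalize so that $H^\pm(p_i)=1$, and put $s_i(x)=p_i\cdot x$. Write $x\preceq y$ if $s_i(x)\le s_i(y)$ for $i=1,2$. Let
$$W=\{\max(s_1,s_2)\le0\},\qquad W'=\{\min(s_1,s_2)\le0\},\qquad Q=\{s_1>0,\ s_2>0\}.$$
A *blow-down* of $T_A$ is a locally uniform limit of $T_A(N_k\,\cdot)/N_k$ with $N_k\to\infty$. By the Lipschitz bound, every sequence $N_k\to\infty$ has a subsequence that gives a blow-down.

For blow-downs $\bar T$ of $T_W$ and $\bar T'$ of $T_{W'}$, define
$$S(y)=\sup_{x\preceq y}\bar T(x),\qquad S'(y)=\inf_{x\succeq y}\bar T'(x).$$
Both functions are finite, Lipschitz, and nondecreasing for $\preceq$. By (5),
$$S\ge\bar T\ge\max(s_1,s_2,0),\qquad S'\le\bar T'\le\min(s_1,s_2)\ \text{ on }Q.\tag{6}$$

**Step 1: $S$ is independent of the blow-down, deterministic, 1-homogeneous and convex.**

Fix $\lambda>1$. Let $w_i$ be given by Lemma 7(a) for $\lambda p_i$, and put $\sigma_i=w_i/\lambda$. Thus $s_i\le\sigma_i=s_i+o(|x|)$. For $y,y'\in\mathbb Z^2$ define
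$$W_y=\{x:\sigma_i(x)\le s_i(y),\ i=1,2\},\qquad X(y,y')=\inf\{n\ge 0:W_{y'}\subset\Phi^n(W_y)\}.$$
The process $X$ is stationary, and $X(y,y'')\le X(y,y')+X(y',y'')$.

We have $W_0\subset W$, and each $x\in W$ is within $o(|x|)$ of $W_0$. Locality and nearest-neighbour growth therefore give
$$T_{W_0}(x)=T_W(x)+o(|x|).\tag{7}$$

Fix $y\in\mathbb Z^2\setminus\{0\}$. For $N\ge1$ put $n=\lceil\lambda N\max(s_1(y),s_2(y),0)\rceil$. We claim that there are a deterministic $J$ and a finite $r_0(\omega)$ such that
$$T_{W_0}(x)\le n\qquad\text{for all }x\in W_{Ny}\text{ with }|x|\ge\max(JN,r_0).\tag{8}$$
Indeed, such an $x$ satisfies $x\preceq Ny$. If $J$ is large, one coordinate, say $s_2(x)$, is then at most $-c|x|$. If $J$ and $r_0$ are large, it follows that $\sigma_2<0$ throughout $B_{Rn}(x)$. In this ball $W_0$ coincides with $\{w_1\le0\}$. Finally,
$$G^nw_1(x)\le w_1(x)-n\le\lambda Ns_1(y)-n\le0,$$
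so (8) follows from locality.

We now estimate $X(0,Ny)=\sup_{W_{Ny}}T_{W_0}$. Use (7) for $|x|\le JN$, and (8) and (6) for $|x|>JN$. For a lower bound, note that if $y-x\in Q$, then the rounded point $Nx$ lies in $W_{Ny}$ for large $N$. Along any sequence $N_k$ defining $\bar T$, we obtain
$$S(y)\le\liminf_k\frac{X(0,N_ky)}{N_k}\le\limsup_k\frac{X(0,N_ky)}{N_k}\le\lambda S(y).\tag{9}$$

By (8) and the Lipschitz bound on $T_{W_0}$, we also have $X(0,Ny)\le CN+Z(\omega)$ for all $N\ge1$. Here $C$ is deterministic and $Z$ is finite, but $Z$ need not be integrable. So we pass to the first-return map of $\tau_y$ on the event $\{Z\le b\}$, with return times $n_1<n_2<\cdots$.

On this event $n_1$ is integrable by Kac's lemma, and hence so is $X(0,n_1y)\le Cn_1+b$. The theorems of Kingman and Birkhoff show that $X(0,n_jy)/n_j$ converges to some $L(\omega)$, and that $n_{j+1}/n_j\to1$. Taking $b$ large covers almost every $\omega$.

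Any sequence $N_k$ can be replaced by an asymptotically equivalent sequence of return times without changing its blow-down. Thus (9) gives $S(y)\le L\le\lambda S(y)$ for every blow-down. Letting $\lambda\downarrow1$ along a sequence shows that all the possible functions $S$ agree on $\mathbb Z^2$. Their family is invariant under $S\mapsto S(a\,\cdot)/a$ for every $a>0$. Hence they agree everywhere, and $S$ is 1-homogeneous.

The family of blow-downs does not change when $\omega$ is shifted, because $T_W-T_{z+W}$ is bounded. So $S$, which is measurable by (9), is deterministic.

Now (9) holds along the full sequence of integers. In the inequality
$$X(0,N(y+y'))\le X(0,Ny)+X(Ny,N(y+y')),$$
the last term has the law of $X(0,Ny')$. Dividing by $N$ and passing to the limit in probability gives $S(y+y')\le\lambda S(y)+\lambda S(y')$. Letting $\lambda\downarrow1$ and using homogeneity proves convexity.

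**Step 2: on $Q$, the function $S'$ is independent of the blow-down, deterministic, 1-homogeneous and concave.**

Now take $0<\lambda<1$, and use Lemma 7(b) for $\lambda p_i$. Then $\sigma_i=w_i/\lambda\le s_i$. For lattice points $y\preceq y'$ set
$$W'_y=\{\sigma_1\le s_1(y)\}\cup\{\sigma_2\le s_2(y)\},\qquad X'(y,y')=\max\{n\ge0:\Phi^n(W_y')\subset W'_{y'}\}.$$
This process is finite, nonnegative, stationary, and superadditive along increasing chains. Also $X'(0,Ny)+1$ is the minimum of $T_{W_0'}$ over the complement of $W'_{Ny}$. As in (7), $T_{W_0'}=T_{W'}+o(|x|)$.

Fix $y\in Q\cap\mathbb Z^2$ and put $n=\lfloor\lambda N\min(s_1(y),s_2(y))\rfloor$. Every $x\notin W'_{Ny}$ satisfies $x\succeq Ny$. Suppose also that $|x|\ge JN$, with $J$ and $N$ large. Then one of the $\sigma_i$, say $\sigma_2$, is positive throughout $B_{Rn}(x)$. In this ball $W_0'$ coincides with $\{w_1\le0\}$. Since $G^nw_1(x)\ge w_1(x)-n>0$, we get $T_{W_0'}(x)>n$.

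The region $|x|\le JN$ is treated as in Step 1. Together with (6), this gives
$$\lambda S'(y)\le\liminf_k\frac{X'(0,N_ky)}{N_k}\le\limsup_k\frac{X'(0,N_ky)}{N_k}\le S'(y).$$
Kingman's theorem applies directly to the nonpositive process $-X'$. We conclude as in Step 1, letting $\lambda\uparrow1$.

**Step 3: a new normal gives a new speed.**

Suppose that $S$ is differentiable at some $x_0\in Q$, with gradient $q=a_1p_1+a_2p_2$ and $a_1,a_2>0$. By convexity, all subgradients near $x_0$ are close to $q$. Together with monotonicity, this gives
$$\bar T(x')\le S(x')\le S(x)-c\min(|x-x'|,1)\qquad\text{for $x$ near $x_0$ and all }x'\preceq x .$$
So the supremum defining $S(x)$ is approached only as $x'\to x$. Hence every blow-down $\bar T$ equals $S$ in a fixed neighbourhood of $x_0$. By Lemma 6, $q\in\mathcal K$, and we are done. The same argument, with the inequalities reversed, applies to $S'$.

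**Step 4: the remaining case.**

We may now assume that at each point of $Q$ where $S$ or $S'$ is differentiable, its gradient is $ap_1$ or $ap_2$ for some $a\ge0$.

Choose $y^*$ with $s_1(y^*)=1$ and $s_2(y^*)$ very negative. For every $x\preceq y^*$, the sets $W$ and $\{s_1\le0\}$ coincide in $B_{2R}(x)$. Locality and (5) give $S(y^*)\le1$. If $\nabla S(y)=ap_1$, then convexity and homogeneity give
$$a=ap_1\cdot y^*\le S(y^*)\le1,\qquad S(y)=as_1(y).$$
The same holds with the indices exchanged. Thus $S\le\max(s_1,s_2)$ almost everywhere in $Q$, hence everywhere in $Q$.

Next choose $y^*$ with $s_1(y^*)=1$ and $s_2(y^*)$ very large. Locality and (5) give $S'(y^*)\ge1$. If $\nabla S'(y)=ap_1$, concavity and homogeneity give $a\ge S'(y^*)\ge1$ and $S'(y)=as_1(y)$. Exchanging the indices as before, we get $S'\ge\min(s_1,s_2)$ in $Q$.

Let $\xi$ satisfy $s_1(\xi)=s_2(\xi)=1$. Put $q=(p_1+p_2)/2$ and $P=\{\ell_q\le0\}$. We have $W\subset P\subset W'$ and $S(\xi)\le1\le S'(\xi)$. Therefore $T_P(N\xi)/N\to1$ almost surely.

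By Lemma 5 there are points $z_N=-N\xi+o(N)$ with $T_{z_N+P}(0)=N+o(N)$. In other words, the first $n$ for which $G^n\ell_q(0)\le q\cdot z_N=-N+o(N)$ is $N+o(N)$. The sequence $G^n\ell_q(0)$ has bounded increments, so $G^N\ell_q(0)=-N+o(N)$. Thus $q\in\mathcal K$. ∎

### 2.4. Proof of Theorem 3

Apply Kingman's theorem to the subadditive process $T_{\{y\}}(y')$, which is Lipschitz in both variables. It follows that $T_{\{0\}}(Nx)/N$ converges locally uniformly to a deterministic, Lipschitz, 1-homogeneous function $S_0(x)\ge|x|/R$.

By Lemma 6, $\nabla S_0(x)\in\mathcal K$ at every point $x\ne0$ of differentiability. At such points $\nabla S_0(x)\cdot x\ge|x|/R$. Taking $x$ close to a given unit vector $e$, we find $q\in\mathcal K$ with $q\cdot e>0$. So $\mathcal K$ lies in no closed half-plane.

If $\mathcal K\ne\mathbb R^2$, a component of its complement is therefore an open sector of angle less than $\pi$ whose boundary rays lie in $\mathcal K$. This contradicts Proposition 8. Hence $H^+=H^-=:H$.

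The rest is the standard argument for monotone schemes [BS]. The rescaled functions in Theorem 3 are precompact by the Lipschitz bounds. Let $U$ be a limit. Suppose $\chi$ is smooth and $U-\chi$ has a local maximum at $(t_0,x_0)$, with $t_0>0$. Put $p=\nabla\chi(t_0,x_0)$. Then
$$U(t_0-h,x)\le U(t_0,x_0)-h\chi_t(t_0,x_0)+p\cdot(x-x_0)+o(h)\qquad\text{for }|x-x_0|\le Rh.$$
Apply $G^{\lfloor h/\varepsilon\rfloor}$ to the approximating functions, and use monotonicity, locality and (4). This gives $0\le-h\chi_t-hH(p)+o(h)$, so $U$ is a subsolution of (2). The supersolution property is symmetric. Uniqueness for (2) completes the proof. ∎

## 3. Proof of Theorem 1

We may take the probability space to be the set of pairs $(V,f)$ satisfying (I). This set is compact under local uniform convergence.

If the subgroup $h\mathbb Z^2$ does not act ergodically, then the $\mathbb R^2$-action has a nonzero eigenfrequency in $(2\pi/h)\mathbb Z^2$. There are only countably many eigenfrequencies, so this excludes only countably many $h$. After a parabolic rescaling, we may assume that $\mathbb Z^2$ acts ergodically.

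Besides the maximum principle and interior Schauder estimates, we use three standard facts.

- **Liouville property.** A bounded function on $\mathbb R^2$ with $\mathcal Lu\le0$ is constant.
- **Gaussian bound** [SC]. The semigroup $P_s=e^{s\mathcal L}$ satisfies $P_s\mathbf 1_{\mathbb R^2\setminus B_r(x)}(x)\le Ce^{-r^2/(Cs)}$.
- **Approximate locality.** Let $u$ be a solution and $v\ge0$ a bounded supersolution, with $u(0,\cdot)\le v(0,\cdot)$ on $B_r(x)$. Then
$$u(s,x)\le v(s,x)+e^{C_1s+1-r}.\tag{10}$$
This follows by comparing $u-v$ with $\exp(C_1s+\sqrt{1+|y-x|^2}-r)$.

All constants in this section are uniform over the class (I).

### 3.1. Increasing solutions

We first construct stationary subsolutions $\psi_y$, $y\in\mathbb R^2$, such that for a fixed $\rho$,
$$(1-\tfrac32\theta)\mathbf 1_{B_1(y)}\le\psi_y\le(1-\theta)\mathbf 1_{B_\rho(y)} .$$

Fix a smooth function $0\le\chi\le1$, supported in $B_1(0)$ and not identically zero. For $\rho\ge2$, solve $-\mathcal L\psi_y=\kappa\chi(\cdot-y)$ in $B_\rho(y)$ with zero boundary values. Choose $\kappa>0$ so that $\max\psi_y=1-\theta$. The maximum is attained in $B_1(y)$. Testing the equation against a fixed cutoff shows that $\kappa\le C$.

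As $\rho\to\infty$, compactness and the Liouville property give $\kappa\to0$ and $\psi_y\to1-\theta$ on $B_1(y)$, uniformly over (I). Fix $\rho$ so that $\kappa\le\gamma(\theta/2)$ and $\psi_y\ge1-\frac32\theta$ on $B_1(y)$. Extended by zero, $\psi_y$ is then a subsolution. The construction commutes with translations.

For $A\subset\mathbb Z^2$, let $u_A$ be the solution with initial value $\max_{y\in A}\psi_y$. It is nondecreasing in $t$. Put
$$t_A(x)=\inf\{t\ge0:u_A(t,\cdot)\ge\psi_x\},\qquad x\in\mathbb R^2 .$$
Thus $t_A=0$ on $A$. We set $u_\emptyset=0$ and $t_\emptyset=\infty$.

For $V\equiv1$, the following bounded-width estimates are essentially due to Zlatoš [Z1]. In the plane they have a short proof.

**Lemma 9.** For $A\ne\emptyset$:

(a) $|t_A(x)-t_A(y)|\le C_0(1+|x-y|)$.

(b) For each $\eta>0$, $u_A(t,\cdot)\ge1-\eta$ on $B_1(x)$ whenever $t\ge t_A(x)+C_\eta$.

(c) $u_A(t,x)\le Ce^{-c(t_A(x)-t)}$.

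(d) $\partial_tu_A\ge\mu>0$ wherever $t\ge1$ and $\theta/2\le u_A\le1-\theta$.

*Proof.* We claim that for all $\zeta,\eta,r>0$ there is $C$ such that
$$u_A(t,x)\ge\vartheta(x)+\zeta\quad\Longrightarrow\quad u_A(t+C,\cdot)\ge1-\eta\ \text{ on }B_r(x).\tag{11}$$
Otherwise, translate a sequence of counterexamples to the origin and pass to a limit. We obtain a nondecreasing solution $u$ on $t>0$, in a medium satisfying (I), with $u(t,0)\ge\vartheta(0)+\zeta$ and $u(t,y)\le1-\eta$ for some $y$ and all $t$. Its limit as $t\to\infty$ is a steady state with $\mathcal Lu\le0$, hence a constant $b$. But then $f(0,b)=0$ and $\vartheta(0)<b<1$, contrary to (I).

Since $u_A(t_A(x),x)\ge\vartheta(x)+\theta/2$, (11) gives (b). It also gives $t_A(y)\le t_A(x)+C$ for $|x-y|\le1$, and hence (a).

To prove (c), fix a small $\zeta>0$. If $f(x,u)>\zeta u$, then $u\ge\vartheta(x)+\zeta\theta/M$. By (11),
$$\partial_tu_A\le\mathcal Lu_A+\zeta u_A+M\mathbf 1_{\{t_A\le t+C_\zeta\}}.$$
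By (a), we may also assume that $u_A(0,\cdot)\le\mathbf 1_{\{t_A\le C_\zeta\}}$. With $E_s=\{t_A\le t-s+C_\zeta\}$, Duhamel's formula gives
$$u_A(t,x)\le e^{\zeta t}P_t\mathbf 1_{E_t}(x)+M\int_0^te^{\zeta s}P_s\mathbf 1_{E_s}(x)\,ds .$$
We may assume that $D:=t_A(x)-t-C_\zeta-C_0\ge0$. By (a), $\operatorname{dist}(x,E_s)\ge(D+s)/C_0$. The Gaussian bound gives $P_s\mathbf 1_{E_s}(x)\le Ce^{-c(D+s)}$, with $c$ independent of $\zeta$. Choosing $\zeta=c/2$ proves (c).

By (b) and (c), $u_A(t,x)\ge\theta/2$ implies $u_A(t+C,x)\ge1-\theta/2$. If (d) failed, compactness would give a nondecreasing solution $u$ on $t>-1$ with
$$u_t(0,0)=0,\qquad u(0,0)\le1-\theta,\qquad u(C,0)\ge1-\theta/2 .$$
Comparison of time differences gives $u_t(0,\cdot)\ge e^{-Ms}P_su_t(-s,\cdot)$ for $0<s<1$. Hence $u_t\equiv0$ for $-1<t<0$. By forward uniqueness $u$ is steady, a contradiction. ∎

We use (d) through a time-acceleration device of the kind used in [ZZ1]. Let $\delta\in(0,1)$, $C\ge1$, and $0<\eta\le\min(\theta/2,\delta\mu/M)$. Then
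$$(s,y)\mapsto u_A(C+(1+\delta)s,y)+\eta\quad\text{is a supersolution of (1).}\tag{12}$$
Indeed, we need $\delta\,\partial_tu_A+f(y,u_A)\ge f(y,u_A+\eta)$. If $u_A\le\theta/2$, the right side vanishes. If $u_A\ge1-\theta$, use the monotonicity of $f$. In the remaining range, use (d).

### 3.2. Approximation by growth rules

For large $r$, put $R=(C_1+1)r$ and
$$\Phi_r(A)=\{x\in\mathbb Z^2:t_{A\cap B_R(x)}(x)\le r\}.$$
By comparison and Lemma 9(a), this is a growth rule. Write $A_t=\{x\in\mathbb Z^2:t_A(x)\le t\}$.

**Lemma 10.** For each $\delta\in(0,1)$ there is $r(\delta)$ such that, for all $r\ge r(\delta)$, all $A$ and all $n$,
$$\Phi_r^n(A)\subset A_{nr},\qquad A_{r+n(1-\delta)r}\subset\Phi_r^n(A_r).\tag{13}$$
Moreover, $A_r$ lies within distance $Cr$ of $A$.

*Proof.* Since $u_{A_t}(0,\cdot)\le u_A(t,\cdot)$, comparison gives $\Phi_r(A_t)\subset A_{t+r}$. This proves the first inclusion. The last assertion follows from (10) with $v=0$.

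For the second inclusion, it suffices to show that $A_{t+(1-\delta)r}\subset\Phi_r(A_t)$ for $t\ge r$. Let $x\notin\Phi_r(A_t)$ and put $E=A_t\cap B_R(x)$, so that $t_E(x)>r$. Fix $\eta$ as in (12). For a large constant $C=C(\eta)$ and $r\ge C$,
$$u_A(t-C,y)\le u_E(C,y)+\eta\qquad\text{for }y\in B_{R-1}(x).$$
Indeed, if the lattice point nearest to $y$ lies in $A_t$, then it lies in $E$, and Lemma 9(b) applies. Otherwise $t_A(y)\ge t-2C_0$, and Lemma 9(c) applies.

Now use (10) and (12) with $s=(1-\delta)r+C$:
$$u_A(t+(1-\delta)r,x)\le u_E\big((1-\delta^2)r+3C,\ x\big)+\eta+e^{C_1s+2-R}.$$
By Lemma 9(c), the right side is at most $\eta+o(1)$ as $r\to\infty$, uniformly in $A$, $t$ and $x$. For large $r$ it is less than $1/2\le\psi_x(x)$. Hence $x\notin A_{t+(1-\delta)r}$. ∎

*Proof of Theorem 1.* Apply Theorem 3 to $\Phi_r$ for all large integers $r$, and denote the resulting Hamiltonian by $rH_r$. Each $H_r$ is $(C_1+1)$-Lipschitz.

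Take $A=\{\ell_e\le0\}$, with $|e|=1$, in (13). For $c>0$ and large $t$, the rounded point $cte$ belongs to $A_t$ if $c<H_r(e)$. It does not belong to $A_t$ if $c>H_r(e)/(1-\delta)$. Thus
$$(1-\delta)H_{r'}\le H_r\qquad\text{for all }r,r'\ge r(\delta).$$
So $H_r$ converges locally uniformly to a Lipschitz, 1-homogeneous $H$ that is positive away from $0$. The corresponding solutions $U_r$ of (2) converge locally uniformly to $U$.

*Convergence to $1$.* Let $\mathcal C\subset\{t>0,\ U<0\}$ be compact. Choose $\beta$ small and $r$ large so that $U_r(t-\beta,x)<-3\beta$ on $\mathcal C$. Let $A=\{y\in\mathbb Z^2:\varphi(\varepsilon y)\le-2\beta\}$. For small $\varepsilon$ we have $u^\varepsilon\ge u_A$. Theorem 3 and (13) give $t_A(x/\varepsilon)\le(t-\beta)/\varepsilon+C$ on $\mathcal C$. Lemma 9(b) now gives uniform convergence to $1$.

*Convergence to $0$.* Let $\mathcal C\subset\{t>0,\ U>0\}$ be compact. Choose $\delta$ small, and then $r\ge r(\delta)$ large, so that for all small $\eta>0$,
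$$U_r\Big(\frac{1+2\delta}{1-\delta}\,t,\ x\Big)>4\eta\qquad\text{on }\mathcal C .$$
Let $A=\{y\in\mathbb Z^2:\varphi(\varepsilon y)\le2\eta\}$. For small $\varepsilon$, Lemma 9(b) gives $u^\varepsilon(0,\cdot)\le u_A(C_\eta,\cdot)+\eta$. Also $A_r\subset\{\varphi(\varepsilon\,\cdot)\le3\eta\}$. Theorem 3 and (13) give $t_A(x/\varepsilon)\ge(1+2\delta)t/\varepsilon-C$ on $\mathcal C$. By (12) and Lemma 9(c),
$$u^\varepsilon(t/\varepsilon,x/\varepsilon)\le u_A\big(C_\eta+(1+\delta)t/\varepsilon,\ x/\varepsilon\big)+\eta\le\eta+o(1)$$
uniformly on $\mathcal C$. Since $\eta$ is arbitrarily small, the proof is complete. ∎

*Proof of Corollary 4.* Rescale as above so that $\mathbb Z^2$ acts ergodically. Let $\Psi_t$ be the evolution of closed sublevel sets under $U_t+F(x,\nabla U)=0$; see [BSS]. It is a monotone semigroup with speed of propagation at most $M$, and $\Psi_t(E)\supset E+B_{t/M}(0)$.

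For $r>2M$, the map $\Phi_r(A)=\mathbb Z^2\cap\Psi_r(A)$ is therefore a growth rule of range $O(r)$. Passing to a nearest lattice point and back gives $\Psi_{r-M}(A)\subset\Psi_M(\Phi_r(A))$. By induction,
$$\Phi_r^n(A)\subset\Psi_{nr}(A),\qquad\Psi_{M+n(r-2M)}(A)\subset\Psi_M(\Phi_r^n(A)).$$
These inclusions replace (13), and show as above that $H_r$ converges.

If $E$ is closed and $A$ consists of the lattice points within distance $1$ of $E$, then $E\subset\Psi_M(A)$ and $A\subset\Psi_M(E)$. Apply this to the sublevel sets of $\varphi(\varepsilon\,\cdot)$. Theorem 3 gives, locally uniformly,
$$U_r\big(t/(1-2M/r),x\big)-o(1)\le U^\varepsilon(t,x)\le U_r(t,x)+o(1).$$
Let $\varepsilon\to0$ and then $r\to\infty$. ∎

## 4. Proof of Theorem 2

It suffices to treat $d=3$. In higher dimensions, let $a$ depend only on the first three coordinates.

For $z\in\mathbb Z^3$ write
$$z^{i,j}=z+(i,j,-1),\qquad i\in\{-1,0,1\},\quad j\in\{-1,1\}.$$
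We build a medium whose ignition times imitate the recursion
$$T(z)=\text{delay}(z)+\min_i\max_jT(z^{i,j}).$$
The pattern of delays follows the idea of Ziliotto's counterexample for nonconvex Hamilton–Jacobi equations [Zi]; see also [FeS, GZ]. The main task is to realize this game with a scalar ignition equation.

### 4.1. A thermal AND gate

Let $h_E(t,x)$ be the probability that Brownian motion with generator $\Delta$, started at $x$, hits $E$ by time $t>0$. Set $h_E=0$ for $t\le0$. For $|x|\ge r$,
$$h_{B_r(0)}(t,x)=\frac r{|x|}\operatorname{erfc}\Big(\frac{|x|-r}{2\sqrt t}\Big)\le\frac r{|x|}.\tag{14}$$

Consider the balls $B^\pm=B_1(\pm De_2)$. When $D=1/\vartheta$, each of them is hit from $0$ with probability $\vartheta$, and their union is hit with strictly larger probability. Increasing $D$ slightly, we can fix $D>1$ and $\eta,t_0,t_1>0$ such that
$$\frac1D+4\eta<\vartheta,\qquad h_{B^+\cup B^-}(t_1,0)>\vartheta+3\eta,\qquad h_{B_1(0)}(t_0,x)\le\eta\ \text{ for }|x|\ge D.\tag{15}$$
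Thus two hot balls bring the midpoint above the ignition temperature, while one does not. Dilating this gate by $\lambda$ multiplies its time scale by $\lambda^2$.

Choose $\Lambda>1$ so large that
$$b:=t_0\Lambda^2/2\ge2K(t_1+2).$$

### 4.2. Random gate sizes

Attach to the sites $z\in\mathbb Z^3$ mutually independent sizes $r_z$ and types $\iota_z$. The type is uniform on $\{1,2\}$, and $\mathbb P(r_z>r)=r^{-3}$ for $r\ge1$. The *sheet* of $z$ is
$$\{y\in\mathbb Z^3:\ y_{\iota_z}=z_{\iota_z},\ |y-z|_\infty\le r_z\}.$$
Every site lies in its own sheet. Since $\mathbb Er_z^2<\infty$, it lies in only finitely many sheets almost surely. Put $\lambda(y)=1$ if the largest sheet containing $y$ has type $1$, and $\lambda(y)=\Lambda$ otherwise. The field $\lambda$ is a factor of an i.i.d. field, so it is ergodic, and even mixing.

Let $Q_n=[-4n,4n]^3\cap\mathbb Z^3$.

**Lemma 11.** Almost surely, each of the following holds along some sequence $n\to\infty$, with integers $k=o(n)$:

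- **(F)** $\lambda=1$ on $Q_n\cap\{z_1=k\}$;
- **(S)** $\lambda=\Lambda$ on $Q_n\cap\{z_2=k\}$.

*Proof.* Consider the independent events that $r_z>5n$ and the sheet of $z$ meets $Q_n$. Each has probability at most $1/2$. The sum of their probabilities is at most
$$Cn\sum_{y\in\mathbb Z^2}(n+|y|)^{-3}\le C'.$$
Fix $\delta\in(0,1)$ and a type. With probability at least $c\delta^3$, exactly one of these events occurs, and its site has that type and satisfies $|z|_\infty\le\delta n$. This sheet covers its whole plane section of $Q_n$, and is larger than every other sheet meeting $Q_n$.

Let $k_n$ be the least $|k|\le n$ for which the corresponding property, (F) or (S), holds. Set $k_n=\infty$ if there is none. By the reverse Fatou lemma, the event $\{\liminf k_n/n\le\delta\}$ has positive probability. It is translation invariant, so it has probability one. Let $\delta\to0$. ∎

### 4.3. The medium

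Place *gates* at the points $q_{z,i}=z+ie_1/4$. From $q_{z,i}$ draw three segments of length $1/10$, called *stubs*:

- one in direction $e_3$, which belongs to $z$;
- for each $j=\pm1$, one in direction $je_2$, which belongs to $z^{i,j}$.

Each site owns nine stubs. Join the outer endpoints of the stubs of $0$ to a common point by polygonal arcs in general position, and translate by $\mathbb Z^3$. We obtain connected finite unions of segments $\Gamma_z=z+\Gamma_0$. Because the dimension is three, distinct $\Gamma_z$ meet only at gates. Each gate is at distance at least some $c_0\in(0,1/10)$ from all segments other than its own three stubs.

Dilate this picture by a large factor $L$. At each gate $Lq_{z,i}$, remove the initial length $D\lambda(z)$ from the two stubs in directions $\pm e_2$. Attach a closed ball of radius $\lambda(z)$, called a *heater*, centred at each of the two new endpoints.

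This turns $L\Gamma_z$ into a connected compact set $E_z$, made of wires and six heaters. For large $L$ the sets $E_z$ are disjoint. Moreover, the centre of a heater of radius $\lambda$ is at distance at least $D\lambda$ from every $E_z$ other than its own.

For a small $\rho\in(0,1)$, let $O_z$ be the closed $\rho$-neighbourhood of $E_z$. There is an integer $m_0$, independent of large $L$, such that $O_z\subset B_{(m_0-2)L}(Lz)$.

Let $a$ be a Lipschitz function of the distance to $\bigcup_zE_z$, with values in $[a_0,a_1]$. We take $a=a_1$ at distance at most $\rho/2$, and $a=a_0>0$ at distance at least $\rho$.

The parameters will be chosen in this order: $L$ large, $\rho$ small, $a_0$ small, $a_1$ large. None of the choices depends on the field $\lambda$. In Lemmas 12 and 13, $u$ solves $u_t=\Delta u+a(x)g(u)$ with
$$\mathbf 1_{\{x_3<0\}}\le u(0,\cdot)\le\mathbf 1_{\{x_3<L\}} .$$

### 4.4. Ignition is not early

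**Lemma 12.** One can choose $L,\rho,a_0$ so that the following holds for every $a_1\ge a_0$. Suppose that $T_-:\mathbb Z^3\to[0,\infty)$ is $3b$-Lipschitz, that $T_-(z)\le b(z_3-m_0)_+$, and that
$$T_-(z)\le t_0\lambda(z)^2+\min_i\max_jT_-(z^{i,j})\qquad\text{for all }z.\tag{16}$$
Then $u(t,x)<\vartheta$ whenever $x\in O_z$ and $0<t\le T_-(z)$.

*Proof.* Put $\zeta=a_0\operatorname{Lip}(g)$, which we take to be at most $1$. Define
$$\bar u(t,x)=e^{L+2t-x_3}+\sum_{y\in\mathbb Z^3}e^{\zeta(t-T_-(y))}\,h_{O_y}\big(t-T_-(y),x\big).$$
The series converges locally uniformly. Hitting probabilities are supercaloric, so $\bar u$ is a lower semicontinuous supersolution of $\bar u_t=\Delta\bar u+\zeta\bar u$. We claim that
$$\bar u(t,x)<\vartheta\qquad\text{for }x\in O_z,\ 0<t\le T_-(z).\tag{17}$$

Fix such $t$ and $x$. The term $y=z$ vanishes, and $t-T_-(y)\le3b|y-z|$ for every $y$.

*Distant sources.* We have $z_3>m_0$ and $x_3\ge L(z_3-m_0+2)$. If $L\ge2b$, the first term of $\bar u$ is therefore at most $e^{-L}$.

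If $|y-z|\ge4m_0$, then $\operatorname{dist}(x,O_y)\ge L|y-z|/2$. The term indexed by $y$ is then at most $C\exp\big((3b-cL^2/b)|y-z|\big)$.

There remain boundedly many $y$, each with exponential prefactor at most $e^{12bm_0\zeta}$. Bound $h_{O_y}$ by the sum of the hitting probabilities of its thickened wires and heaters. By (14), a heater whose gate is at distance at least $c_0L/2$ from $x$ contributes $O(1/L)$. Fix $L$ so that all contributions listed so far total at most $\eta$.

*Wires.* With $L$ fixed, distinct sets $E_y$ are separated by a uniform positive distance. Segments have zero Newtonian capacity in $\mathbb R^3$. So the remaining thickened wires contribute $o(1)$ as $\rho\to0$, uniformly in $x$.

*The nearby gate.* At most one gate lies within $c_0L/2$ of $x$. If there is one, then $z$ owns one of its stubs. There are two cases.

- If $z$ owns a heater there, that heater contributes nothing. The other heater has hitting probability at most $1/D+o(1)$ as $\rho\to0$.
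- Otherwise the gate is $Lq_{z,i}$ for some $i$. By (16), $t-T_-(z^{i,j})\le t_0\lambda(z)^2$ for at least one $j$. By (14) and (15), the two hitting probabilities total at most $1/D+\eta+o(1)$.

For small $\rho$ we conclude that
$$\bar u(t,x)\le\eta+e^{12bm_0\zeta}(1/D+2\eta).$$
By (15), this is less than $\vartheta$ if $a_0$ is small. This proves (17).

If $x\in O_z$ and $t>T_-(z)$, then $\bar u(t,x)\ge1$. So at every point where $\bar u<1$, either $a=a_0$, or $g(\bar u)=0$ by (17). In both cases $a\,g(\bar u)\le\zeta\bar u$. Hence $\min(\bar u,1)$ is a viscosity supersolution of the nonlinear equation. It dominates $u$ initially, so comparison gives $u\le\bar u$. ∎

### 4.5. Ignition is not late

Let $T_+(z)$ be the infimum of the times $s\ge0$ such that $u\ge1-\eta$ on $[s,\infty)\times E_z$.

**Lemma 13.** If $a_1$ is large, then $T_+(z)\le1$ for $z_3\le-m_0$, and
$$T_+(z)\le t_1\lambda(z)^2+1+\min_i\max_jT_+(z^{i,j})\qquad\text{for all }z.\tag{18}$$

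*Proof.* By the spreading theorem of Aronson and Weinberger [AW], there is $r_1$ such that the solution of $v_t=\Delta v+g(v)$ with initial value $(\vartheta+\eta)\mathbf 1_{B_{r_1}}$ tends to $1$ locally uniformly. So there are $r_2$ and $t_2$ such that the corresponding Dirichlet solution in $B_{r_2}$ is at least $1-\eta$ on $[t_2,2t_2]\times B_{r_1+1}$. Since $1-\eta>\vartheta+\eta$, comparison extends this bound to all $t\ge t_2$.

Rescale space by $a_1^{-1/2}$ and time by $a_1^{-1}$. For large $a_1$, the rescaled ball $B_{r_2}$, centred at any point of $E_z$, lies in $\{a=a_1\}$. Any two points of $E_z$ are joined within $E_z$ by $O(\sqrt{a_1})$ steps of length at most $a_1^{-1/2}$. Comparison along such a chain costs total time $O(a_1^{-1/2})$.

Thus, for any fixed $\rho'>0$ and all sufficiently large $a_1$,
$$u(s,\cdot)\ge\vartheta+\eta\ \text{ on }B_{\rho'}(x)\text{ for some }x\in E_z\quad\Longrightarrow\quad T_+(z)\le s+1.\tag{19}$$
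This gives the first assertion.

Now suppose that $s>\max_jT_+(z^{i,j})$. Let $B$ be the union of the two heaters at $Lq_{z,i}$. Since $u_t\ge\Delta u$, we have $u(s+t,\cdot)\ge(1-\eta)h_B(t,\cdot)$. By (15) and scaling,
$$u\big(s+t_1\lambda(z)^2,\cdot\big)\ge\vartheta+\eta$$
on a ball about $Lq_{z,i}\in E_z$ whose radius does not depend on $a_1$. Now (19) gives (18). ∎

### 4.6. Conclusion

Note that $Lne_3\in E_{ne_3}$. Set $c_+=L/(t_1+2)$ and $c_-=2L/b$, so that $c_+\ge Kc_-$.

**Fast scales.** Suppose (F) holds, with $n$ large and $k=o(n)$. Iterate (18) $n+m_0$ times, starting from $ne_3$. Choose $i$ so as to move the first coordinate to $k$ and then keep it there. Whatever the choices of $j$, the path stays in $Q_n$, and at most $|k|$ of its steps have $\lambda=\Lambda$. Hence
$$T_+(ne_3)\le1+(n+m_0)(t_1+1)+|k|t_1\Lambda^2<n(t_1+2).$$
Therefore
$$u(Ln/c_+,\,Lne_3)\ge1-\eta>\vartheta.\tag{20}$$

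**Slow scales.** Suppose (S) holds, with $n$ large and $k=o(n)$. Put
$$\pi(z)=(|z_1|+3z_3-3n)_+,\qquad T_-(z)=b\,\big[z_3-m_0-|z_2-k|-\pi(z)\big]_+ .$$
This function is $3b$-Lipschitz and at most $b(z_3-m_0)_+$.

To verify (16), we may assume that $T_-(z)>0$, so that $z_3>0$. For all $i,j$ we have $\pi(z^{i,j})\le(\pi(z)-2)_+$. There are three cases.

- If $z_2\ne k$, choose $j$ pointing towards $k$. Then $T_-(z^{i,j})\ge T_-(z)$ for every $i$.
- If $z_2=k$ and $\pi(z)\ge2$, then $\pi$ drops by at least $2$. Again $T_-(z^{i,j})\ge T_-(z)$.
- If $z_2=k$ and $\pi(z)<2$, then $z\in Q_n$, so $t_0\lambda(z)^2=2b$. Also $T_-(z^{i,j})\ge T_-(z)-2b$.

So (16) holds. Since $T_-(ne_3)=b(n-m_0-|k|)\ge bn/2$, Lemma 12 gives
$$u(Ln/c_-,\,Lne_3)<\vartheta.\tag{21}$$

By Lemma 11, almost surely each of (20) and (21) holds for infinitely many $n$.

Finally, replace $a(x)$ by $a(x+Y)$, where $Y$ is independent and uniform on $[0,L)^3$. The new field is stationary and ergodic under all translations of $\mathbb R^3$, being a factor of the suspension of an ergodic lattice action. In the unshifted coordinates, the initial value in Theorem 2 becomes $\mathbf 1_{\{x_3<Y_3\}}$, which Lemmas 12 and 13 allow. The points $Lne_3-Y$, at the times in (20) and (21), have the required properties. ∎
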